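\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill $\square$\medskip}

\begin{document}

\title{A subexponential enstrophy bound for the plane Navier-Stokes equations with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent AMS classification scheme numbers: 35Q30, 35B45, 35B41, 76D05

\begin{abstract}
We consider the two-dimensional Navier-Stokes equations in a bounded Lipschitz domain with no-slip boundary conditions. Since the wall produces vorticity, the enstrophy has no useful balance law, and the known a priori bounds for it grow at least like $\exp(CR^2)$ with the Reynolds or Grashof number $R$. We prove that the true growth is slower than any exponential: along every solution, and on the global attractor, the enstrophy is at most of order $\exp[CR(\log\log R)^{3/2}/\log R]$. The proof rests on an estimate of the amount of vorticity that the wall can deliver to the interior for a given dissipation of energy. We do not decide whether a polynomial bound holds.
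\end{abstract}

\section{Introduction}
\label{sec:1}

We consider a viscous incompressible fluid in a bounded Lipschitz domain $\Omega\subset\bb R^2$, driven by a time-independent force $f\in L^2(\Omega)^2$, which may be zero. The velocity $u$ and the pressure $p$ solve the Navier-Stokes (NS) system
\begin{equation}
\label{ns}
\left\{\begin{array}{l} \partial_t u + (u\cdot\nabla) u = \nu\Delta u -\nabla p + f, \\ \nabla\cdot u = 0, \\ u|_{t=0} = u^{(0)}, \end{array} \right.
\end{equation}
with the no-slip condition
\begin{equation}
\label{bc}
u\big|_{\partial\Omega} = 0.
\end{equation}
Let $\|\cdot\|$ be the $L^2$ norm and $\lambda_1$ the first eigenvalue of the Stokes operator. The size of the data is measured by the Reynolds number $\|u^{(0)}\|/\nu$ and the Grashof number $G:=\|f\|/(\nu^2\lambda_1)$. Throughout the paper $R$ is any number such that
\begin{equation}
\label{R}
R\ge \max\big\{\|u^{(0)}\|/\nu,\; G,\; 16\big\}.
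\end{equation}

The solution is global and regular, and we ask how large its enstrophy $\|\nabla u\|^2=\|\omega\|^2$ can become. Here $\omega:=\nabla^\perp\cdot u$, with $\nabla^\perp:=(-\partial_{x_2},\partial_{x_1})$, is the vorticity, which obeys
\begin{equation}
\label{vort}
\partial_t\omega+\nabla\cdot(u\,\omega)=\nu\Delta\omega+\nabla^\perp\cdot f .
\end{equation}
On a torus one multiplies \eqref{vort} by $\omega$ and finds, for instance, that $\|\nabla u\|\le\nu\lambda_1^{1/2}G$ on the global attractor. A no-slip wall, on the contrary, is a source of vorticity, whose strength is determined by the flow itself \cite{Li,BP,M}. It adds to the enstrophy balance the term $\nu\int_{\partial\Omega}\omega\,\partial_n\omega$, which has no sign.

For this reason the known bounds for \eqref{ns}-\eqref{bc} ignore the transport structure of \eqref{vort}. They are obtained from Gronwall's lemma, with the dissipated energy in the exponent. The standard one, which goes back to Foias and Prodi \cite{FP}, is
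\begin{equation*}
\|\nabla u\|\le c\,\nu\lambda_1^{1/2}\,G\exp(cG^4)
\end{equation*}
on the attractor, see \cite{CF,FMRT} and \cite[Prop.~2.1]{FMT}. Ladyzhenskaya's method \cite{L} of differentiating the equation in time gives $\exp(CR^2)$, and needs no regularity of the boundary; a recent account with time weights is in \cite{D}. To our knowledge no better dependence on $R$ has been published. These exponentials are inherited by many other estimates, for example in data assimilation \cite{FMT}, and the same difficulty limits the moment bounds for the stochastic equations in \cite{KV}. Simulations of vortices hitting a wall show only a power-like growth \cite{CH,NFS}, and the largest instantaneous growth rate was studied numerically in \cite{S}. It has remained open whether an exponential growth in $R$ can really occur.

Our main result is that it cannot. In every bounded Lipschitz domain the factor $\exp(CR^2)$ can be replaced by $\exp(C\Theta(R))$, where
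\begin{equation}
\label{Theta}
\Theta(R):=\frac{R\,(\log\log R)^{3/2}}{\log R}=o(R).
\end{equation}
This falls short of a bound polynomial in $R$, which we can neither prove nor disprove.

The argument has two steps. We first treat the wall as an unknown source in \eqref{vort} and bound its output. If the energy dissipated in a time interval is $Q$ (in units where $\nu=1$), then the $L^1$ mass of intense vorticity which reaches the interior in that interval is only of order $\Gamma=Q/\log R$. We then show that a flow whose intense vorticity has mass $\Gamma$ can dissipate little more than $\Gamma^2$ in the short time that follows. Together, these facts say that a burst of dissipation must have been prepared by a definite amount of dissipation at every longer time scale. As the total is at most of order $R^2$, this limits the number of scales over which the flow can concentrate.

Several of the tools are borrowed. Multiplying \eqref{vort} by a bounded function of $\omega$ is the method of Constantin's $L^1$ estimate \cite{Co}. The logarithmic cut-off, used together with Hardy's inequality, is Hopf's device for extending boundary data, see \cite{H} and \cite[Chap.~II]{T}. The splitting of the data into a regular part and a part controlled in energy is in the spirit of Calder\'on \cite{Ca} and Gallagher and Planchon \cite{GP}, and we restore the boundary condition by cutting off a stream function as Kato does in \cite{K}. A different estimate in terms of the dissipation, for the vorticity on the wall itself, is due to Vasseur and Yang \cite{VY}.

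\section{Notation and formulation of the main results}
\label{sec:2}

We write $\|\cdot\|_p$ for the $L^p$ norm and $(\cdot,\cdot)$ for the scalar product in $L^2$. The spaces $H$ and $V$ are the closures in $L^2$ and $H^1$ of the smooth solenoidal fields with compact support in $\Omega$. The space $V$ is normed by $\|\nabla\cdot\|$, and $V'$ is its dual. For $u^{(0)}\in H$, by the solution of \eqref{ns}-\eqref{bc} we mean the unique weak solution in $C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$, see \cite{T}.

Replacing $u(x,t)$ by $\nu^{-1}\lambda_1^{-1/2}u\big(\lambda_1^{-1/2}x,\,t/(\nu\lambda_1)\big)$, we reduce to the case
\begin{equation}
\label{units}
\nu=\lambda_1=1,\qquad \|u^{(0)}\|\le R,\qquad \|f\|\le R .
\end{equation}
These units are used everywhere except in Theorem~\ref{thm:main}, Corollary~\ref{cor:1} and the comment which follows them. The letter $C$ denotes positive constants which depend only on the shape of $\Omega$ and may change from line to line. We set
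\begin{equation*}
Z(t):=\|\nabla u(t)\|^2=\|\omega(t)\|^2,\qquad D_T(\tau):=\int_{T-\tau}^T Z(t)\,\rmd t .
\end{equation*}
The energy identity and the inequality $\|u\|^2\le Z$ give $\frac{\rmd}{\rmd t}\|u\|^2+Z\le R^2$. Hence
\begin{equation}
\label{energy}
\|u(t)\|\le R\quad\forall\, t\ge0,\qquad D_T(\tau)\le 2R^2\quad\forall\,\tau\le\min\{T,1\}.
\end{equation}

We first recall Ladyzhenskaya's estimate \cite{L}, in a form which is local in time.

\begin{lemma}
\label{lem:lady}
The solution satisfies $\partial_tu\in C((0,\infty);H)\cap L^2_{\rm loc}((0,\infty);V)$. If $0<\tau\le1$ and $\tau<T$, then
\begin{equation}
\label{lady}
Z(T)+\|\partial_tu(T)\|\le \frac{CR^2}{\tau}\,\exp\big[CD_T(\tau)\big].
\end{equation}
\end{lemma}
\proof Let $w=\partial_tu$. Differentiating \eqref{ns} in time and using the inequality $\|w\|_4^2\le C\|w\|\,\|\nabla w\|$, we get
\begin{equation*}
\frac{\rmd}{\rmd t}\|w\|^2+\|\nabla w\|^2\le CZ\|w\|^2 .
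\end{equation*}
By \eqref{ns} and \eqref{energy}, $\|w\|_{V'}\le\|\nabla u\|+\|u\|_4^2+\|f\|\le CR(1+Z^{1/2})$. Put $s=t-T+\tau$. Since $2s\|w\|^2\le s^2\|\nabla w\|^2+\|w\|_{V'}^2$, we have
\begin{equation*}
\frac{\rmd}{\rmd t}\big(s^2\|w\|^2\big)\le CZ\,s^2\|w\|^2+CR^2(1+Z).
\end{equation*}
Therefore $\tau^2\|w(T)\|^2\le CR^2(1+D_T(\tau))\exp[CD_T(\tau)]$. As $Z=(f-w,u)\le R^2+R\|w\|$, inequality \eqref{lady} follows.

To justify the computation, one performs it first for the Galerkin approximations built on the Stokes eigenfunctions. This shows that $w$ belongs to $L^\infty(H)\cap L^2(V)$ on compact subsets of $(0,\infty)$. The differentiated equation then gives $\partial_tw\in L^2(V')$ on the same sets. So $w$ is continuous with values in $H$, and the computation applies to $u$ itself.
\qed

With $\tau$ of order one, \eqref{energy} and \eqref{lady} give the factor $\exp(CR^2)$. We improve on it as follows.

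\begin{theorem}
\label{thm:main}
Let $\Omega\subset\bb R^2$ be a bounded Lipschitz domain. There is a constant $C$, depending only on the shape of $\Omega$, such that for all $\nu>0$, $u^{(0)}\in H$, $f\in L^2(\Omega)^2$, and $R$ satisfying \eqref{R}, the solution of \eqref{ns}-\eqref{bc} obeys
\begin{equation}
\label{main}
\|\nabla u(t)\|^2+\|\partial_tu(t)\|\le\Big(\nu^2\lambda_1+\frac\nu t\Big)\exp\left[\frac{CR\,(\log\log R)^{3/2}}{\log R}\right]\qquad\forall\,t>0 .
\end{equation}
\end{theorem}

The theorem yields bounds of the same size for the global attractor $\mc A$, and for regular data up to the initial time. We use the notation \eqref{Theta}.

\begin{corollary}
\label{cor:1}
i) If $G\ge16$, every $u\in\mc A$ satisfies
\begin{equation*}
\|\nabla u\|\le\nu\lambda_1^{1/2}\,\rme^{C\Theta(G)} .
\end{equation*}
If moreover $\partial\Omega$ is of class $C^2$, then $\|u\|_\infty+\lambda_1^{-1/2}\|\nabla^2u\|\le\nu\lambda_1^{1/2}\,\rme^{C\Theta(G)}$.

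ii) If $\partial\Omega$ is of class $C^2$ and $u^{(0)}\in V$, then
\begin{equation*}
\sup_{t\ge0}\|\nabla u(t)\|^2\le\big(\|\nabla u^{(0)}\|^2+\nu^2\lambda_1\big)\,\rme^{C\Theta(R)} .
\end{equation*}
\end{corollary}
In particular, for $f=0$ and a fixed $u^{(0)}\in V$ in a $C^2$ domain, the largest enstrophy is at most $\exp[o(1/\nu)]$ as $\nu\to0$, whereas Lemma~\ref{lem:lady} alone gives $\exp[O(1/\nu^2)]$.

In Section~\ref{sec:3} we compare the energy dissipated in a short time interval with the energy dissipated just before it. Theorem~\ref{thm:main} and Corollary~\ref{cor:1} are derived in Section~\ref{sec:4} by iterating this comparison.

\section{Dissipation on short time intervals}
\label{sec:3}

From now on $\Lambda:=\log R$. The aim of this section is the following result.

\begin{theorem}
\label{thm:step}
There are constants $R_0$ and $C_*$, depending only on the shape of $\Omega$, with the following property. Let $R\ge R_0$, $0<\tau\le R^{-4}$, and $T>2\Lambda^2\tau$. Suppose that
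\begin{equation}
\label{Q}
\int_{T-2\Lambda^2\tau}^{T-\tau}Z(t)\,\rmd t\le Q,\qquad R^{1/4}\le Q\le2R^2 .
\end{equation}
Then
\begin{equation}
\label{step}
D_T(\tau)\le C_*\,\frac{\log\Lambda}{\Lambda^2}\,Q^2 .
\end{equation}
\end{theorem}

The proof requires three lemmata and some standard properties of bounded Lipschitz domains, which we list first. Let $d\in C^\infty(\Omega)$ be the regularized distance from $\partial\Omega$ \cite[Chap.~VI]{St}, so that
\begin{equation*}
C^{-1}\,\mathrm{dist}(x,\partial\Omega)\le d(x)\le C\,\mathrm{dist}(x,\partial\Omega),\qquad|\nabla d|\le C,\qquad|\nabla^2d|\le C/d .
\end{equation*}
Hardy's inequality \cite{N} states that
\begin{equation}
\label{hardy}
\|\phi/d\|\le C\|\nabla\phi\|\qquad\forall\,\phi\in H^1_0(\Omega).
\end{equation}
Set $S_\delta:=\{x\in\Omega;\ d(x)<\delta\}$, and let $B(x,r)$ be the disc of center $x$ and radius $r$. Since $\partial\Omega$ is a finite union of Lipschitz graphs,
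\begin{equation}
\label{layer}
|S_\delta\cap B(x,r)|\le C\delta r\qquad\forall\,x\in\bb R^2,\quad\forall\,\delta,r>0 .
\end{equation}
The set $\bb R^2\setminus\overline\Omega$ has finitely many components $F_i$. Their closures are disjoint, and $\partial\Omega=\bigcup_i\partial F_i$. There is $L_0>0$ such that, for $0<L\le L_0$,
\begin{itemize}
\item[(a)] $S_{3L}$ is a union of mutually separated open sets $S^i$, with $S^i$ lying within distance $CL$ of $\partial F_i$;
\item[(b)] for each $\xi\in\partial F_i$, the set $F_i\cap B(\xi,CL)$ contains a disc of radius $2L$.
\end{itemize}
We also fix a smooth function $\theta:\bb R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

The first lemma bounds the vorticity which comes from the wall. For $M>0$ let $\beta(s):=\sqrt{M^2+s^2}-M$. Then
\begin{equation}
\label{beta}
\frac13\min\Big\{|s|,\frac{s^2}M\Big\}\le\beta(s)\le\min\Big\{|s|,\frac{s^2}M\Big\},\qquad|\beta'(s)|\le\frac{|s|}M,\qquad0<\beta''(s)\le\frac1M .
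\end{equation}

\begin{lemma}
\label{lem:wall}
Let $M>0$, $0<t_0<t_1$, and $0<\delta_1<\delta_2$ with $m:=\log(\delta_2/\delta_1)\ge1$. Then
\begin{equation}
\label{wall}
\begin{split}
\int_{\Omega\setminus S_{\delta_2}}\beta(\omega(t_1))\,\rmd x\le\;&\frac{Z(t_0)}M+C\Big(\frac1m+\frac1{M\delta_1^2}\Big)\int_{t_0}^{t_1}Z(t)\,\rmd t\\ &+\frac{CR^2(t_1-t_0)}M .
\end{split}
\end{equation}
\end{lemma}
\proof Define $\eta:=\theta\big(1+m^{-1}\log(d/\delta_1)\big)$. This function is smooth, vanishes on $S_{\delta_1}$, equals $1$ outside $S_{\delta_2}$, and satisfies
\begin{equation}
\label{eta}
|\nabla\eta|\le\frac C{m\,d},\qquad|\nabla\eta|\le\frac C{\delta_1},\qquad|\Delta\eta|\le\frac C{\delta_1^2} .
\end{equation}

We want to test \eqref{vort} with $\eta\beta'(\omega)$. By Lemma~\ref{lem:lady}, $\omega\in H^1_{\rm loc}((0,\infty);L^2(\Omega))$, so that $t\mapsto\int\eta\beta(\omega)$ is locally absolutely continuous. For almost every $t$ we have $\partial_t\omega\in L^2$ and $u\omega\in L^{4/3}$. Interior elliptic regularity for \eqref{vort} then gives $\omega\in W^{1,4/3}_{\rm loc}\subset L^4_{\rm loc}$. Hence $u\omega\in L^2_{\rm loc}$ and $\omega\in H^1_{\rm loc}(\Omega)$. The test function is therefore admissible, and we obtain
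\begin{equation*}
\begin{split}
\frac{\rmd}{\rmd t}\int\eta\beta(\omega)+\int\eta\beta''(\omega)|\nabla\omega|^2=\;&\int\beta(\omega)\,u\cdot\nabla\eta+\int\beta(\omega)\Delta\eta\\ &-\int\eta\beta''(\omega)\,f\cdot\nabla^\perp\omega-\int\beta'(\omega)\,f\cdot\nabla^\perp\eta .
\end{split}
\end{equation*}

The first term on the right is the convective flux from the wall. By \eqref{beta}, \eqref{eta}, and \eqref{hardy},
\begin{equation*}
\int\beta(\omega)\,u\cdot\nabla\eta\le\frac Cm\,\|\omega\|\,\|u/d\|\le\frac Cm\,Z .
\end{equation*}
The second term is at most $CZ/(M\delta_1^2)$, because $\beta(\omega)\le\omega^2/M$. The third is at most $\int\eta\beta''(\omega)|\nabla\omega|^2+R^2/(4M)$. The fourth is at most
\begin{equation*}
\frac{CR\,Z^{1/2}}{M\delta_1}\le\frac CM\Big(R^2+\frac Z{\delta_1^2}\Big).
\end{equation*}
Integrating from $t_0$ to $t_1$ and using $\int\eta\beta(\omega(t_0))\le Z(t_0)/M$, we get \eqref{wall}.
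\qed

For the rest of the section we assume the hypotheses of Theorem~\ref{thm:step}. We take $R_0$ so large that $\Lambda\ge64$, $\Lambda^2\le R^{1/32}$, and $R^{-1}\le L_0$ whenever $R\ge R_0$, and we set
\begin{equation}
\label{par}
\Gamma:=\frac Q\Lambda,\quad L:=\sqrt{\Gamma\tau},\quad M:=\frac1{\Lambda\tau},\quad\delta_1:=R^{1/64}\sqrt\tau,\quad\delta_2:=R^{1/32}\sqrt\tau .
\end{equation}
Thus $L$ is the size of a vortex with circulation $\Gamma$ and turnover time $\tau$. By \eqref{Q} we have $\Gamma\ge R^{3/16}$, so that $\delta_2/L\le R^{-1/16}\le\Lambda^{-4}$. In summary,
\begin{equation}
\label{par2}
\Gamma\ge1,\quad L\le\frac1R,\quad m=\frac\Lambda{64},\quad M\delta_1^2\ge\Lambda,\quad\varepsilon:=\Big(\frac{\delta_2}L\Big)^{1/2}\le\frac1{\Lambda^2} .
\end{equation}

\begin{lemma}
\label{lem:split}
There is a time $t_1\in[T-2\tau,T-\tau]$ at which $\omega(t_1)=\omega_a+\omega_b+\omega_c$, where $\omega_c$ vanishes outside $S_{\delta_2}$ and
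\begin{equation}
\label{split}
\|\omega_a\|\le\frac{C\,\Gamma}{\Lambda^{1/2}L},\qquad\|\omega_b\|_1\le C\,\Gamma,\qquad\|\omega_c\|\le\|\omega(t_1)\|\le\frac{\Lambda^{1/2}\,\Gamma}L .
\end{equation}
\end{lemma}
\proof By \eqref{Q} we can choose $t_0\in[T-2\Lambda^2\tau,T-\Lambda^2\tau]$ and $t_1\in[T-2\tau,T-\tau]$ such that
\begin{equation*}
Z(t_0)\le\frac Q{\Lambda^2\tau}=M\Gamma,\qquad Z(t_1)\le\frac Q\tau=\frac{\Lambda\Gamma^2}{L^2} .
\end{equation*}
We apply Lemma~\ref{lem:wall}. The first term on the right of \eqref{wall} is at most $\Gamma$. The second is at most $CQ/\Lambda=C\Gamma$, by \eqref{Q} and \eqref{par2}. The third is at most $CR^2\Lambda^3\tau^2\le C$. Hence
\begin{equation*}
\int_{\Omega\setminus S_{\delta_2}}\beta(\omega(t_1))\,\rmd x\le C\Gamma .
\end{equation*}
Let $\omega_c$ be the restriction of $\omega(t_1)$ to $S_{\delta_2}$. Let $\omega_a$ and $\omega_b$ be its restrictions to the parts of $\Omega\setminus S_{\delta_2}$ where $|\omega(t_1)|\le M$ and $|\omega(t_1)|>M$, respectively. The lower bound in \eqref{beta} gives $\|\omega_b\|_1\le C\Gamma$ and $\|\omega_a\|^2\le CM\Gamma=C\Gamma^2/(\Lambda L^2)$.
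\qed

Next we show that $u(t_1)$ is close in energy to a field which changes little in a time $\tau$.

\begin{lemma}
\label{lem:approx}
There is a smooth solenoidal field $v$, with compact support in $\Omega$, such that
\begin{equation}
\label{v}
\|u(t_1)-v\|^2\le C\,\Gamma^2\log\Lambda,\qquad\|v\|_\infty+\|\nabla v\|+L\|\nabla v\|_\infty\le\frac{C\,\Gamma}L .
\end{equation}
\end{lemma}
\proof In this proof $u$ and $\omega$ stand for $u(t_1)$ and $\omega(t_1)$, extended by zero to $\bb R^2$. By the no-slip condition, $u$ is a solenoidal field in $H^1(\bb R^2)$ with compact support and vorticity $\omega$. Therefore $u=K*\omega$, where $K(x)=(-x_2,x_1)/(2\pi|x|^2)$.

Fix a smooth radial probability density $\rho$ supported in the unit disc, and let $\rho_r(x):=r^{-2}\rho(x/r)$. The kernel $K_r:=\rho_r*K$ is the velocity field of the radial vortex $\rho_r$, that is, $K_r(x)=K(x)\int_{B(0,|x|)}\rho_r$. In particular $K_r=K$ for $|x|\ge r$, and
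\begin{equation}
\label{Kr}
|K-K_r|\le|K|,\qquad|K_r(x)|\le\frac C{r+|x|},\qquad|\nabla K_r(x)|\le\frac C{(r+|x|)^2} .
\end{equation}
We first prove that $U:=\rho_L*u=K_L*\omega$ satisfies the bounds \eqref{v}, with norms taken on $\bb R^2$. We then correct it near the wall.

To deal with $\omega_c$ we use two consequences of \eqref{layer}. Summing over dyadic annuli centered at $x$, and using the Cauchy-Schwarz inequality, we find
\begin{equation}
\label{c1}
\int\frac{|\omega_c(y)|}{(L+|x-y|)^j}\,\rmd y\le C\big(\delta_2L^{1-2j}\big)^{1/2}\|\omega_c\|=CL^{1-j}\,\varepsilon\|\omega_c\|,\qquad j=1,2 .
\end{equation}
Moreover, if a bounded kernel $k$ is supported in $|x|\le L$, then
\begin{equation*}
|k*\omega_c(x)|^2\le C\|k\|_\infty^2\,\delta_2L\int_{B(x,L)}\omega_c^2,
\end{equation*}
and integration in $x$ gives
\begin{equation}
\label{c2}
\|k*\omega_c\|\le CL^2\|k\|_\infty\,\varepsilon\|\omega_c\| .
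\end{equation}
Note that $\varepsilon\|\omega_c\|\le\Lambda^{-3/2}\,\Gamma/L$, by \eqref{par2} and \eqref{split}.

\smallskip
{\it The gradient of $U$.} We have $\|\nabla K_L\|\le C/L$ and $\|\nabla K_L\|_\infty\le C/L^2$. Together with \eqref{c1} for $j=2$ and \eqref{split}, this gives
\begin{equation}
\label{U1}
\|\nabla U\|_\infty\le C\Big(\frac{\|\omega_a\|}L+\frac{\|\omega_b\|_1}{L^2}+\frac{\varepsilon\|\omega_c\|}L\Big)\le\frac{C\,\Gamma}{L^2} .
\end{equation}
Since $U$ is solenoidal, Young's inequality and \eqref{c2} give
\begin{equation}
\label{U2}
\|\nabla U\|=\|\rho_L*\omega\|\le\|\omega_a\|+\frac CL\|\omega_b\|_1+C\varepsilon\|\omega_c\|\le\frac{C\,\Gamma}L .
\end{equation}

{\it The maximum of $U$.} We write $U=\rho_{RL}*u+(K_L-K_{RL})*\omega$. The first term is bounded by $C\|u\|/(RL)\le C/L$, by \eqref{energy}. The kernel in the second term is supported in $|x|\le RL$ and is bounded by $C/(L+|x|)$. Its $L^2$ norm is therefore at most $C\Lambda^{1/2}$. Using \eqref{c1} for $j=1$, we obtain
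\begin{equation}
\label{U3}
\|U\|_\infty\le C\Big(\frac1L+\Lambda^{1/2}\|\omega_a\|+\frac{\|\omega_b\|_1}L+\varepsilon\|\omega_c\|\Big)\le\frac{C\,\Gamma}L .
\end{equation}

{\it The remainder.} We have $u-U=(k_1+k_2)*\omega$, where $k_1$ and $k_2$ are the restrictions of $K-K_L$ to $|x|<L/\Lambda$ and to $L/\Lambda\le|x|\le L$. By \eqref{Kr},
\begin{equation*}
\|k_1\|_1\le\frac L\Lambda,\qquad\|k_2\|_1\le L,\qquad\|k_2\|^2\le\log\Lambda,\qquad\|k_2\|_\infty\le\frac\Lambda L .
\end{equation*}
Hence, by Young's inequality, \eqref{c2}, and \eqref{split},
\begin{equation}
\label{U4}
\begin{split}
\|u-U\|&\le\frac L\Lambda\|\omega\|+L\|\omega_a\|+(\log\Lambda)^{1/2}\|\omega_b\|_1+C\Lambda L\,\varepsilon\|\omega_c\|\\ &\le C\,\Gamma(\log\Lambda)^{1/2} .
\end{split}
\end{equation}

{\it Correction near the wall.} Write $u=\nabla^\perp\psi$ on $\bb R^2$. The function $\psi$ is equal to a constant $c_i$ on each $F_i$. Let $\Psi:=\rho_L*\psi$, so that $U=\nabla^\perp\Psi$. Since $L\le L_0$, property (a) allows us to define
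\begin{equation*}
v:=\nabla^\perp\big[\theta(d/L)\,(\Psi-c_i)\big]\quad\text{in }S^i,\qquad v:=U\quad\text{in }\Omega\setminus S_{2L} .
\end{equation*}
The two expressions agree where both apply. The field $v$ is smooth and solenoidal, and it vanishes on $S_L$.

Let $\xi$ run over a maximal $L$-separated subset of $\partial F_i$. For a suitable $C$, the discs $B(\xi,CL)$ cover $S^i$ and have bounded overlap. By property (b), each of them contains a disc of radius $L$ on which $\Psi=c_i$ and $U=0$. We apply the Poincar\'e inequality in each $B(\xi,CL)$, first to $U$ and then to $\Psi-c_i$, and obtain
\begin{equation*}
\|\Psi-c_i\|_{L^p(S^i)}+L\|U\|_{L^p(S^i)}\le CL^2\|\nabla U\|_p,\qquad p=2,\infty .
\end{equation*}
The first and second derivatives of $\theta(d/L)$ are bounded by $C/L$ and $C/L^2$, respectively. It follows that
\begin{equation*}
\|v-U\|_{L^p(\Omega)}+L\|\nabla(v-U)\|_{L^p(\Omega)}\le CL\|\nabla U\|_p,\qquad p=2,\infty .
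\end{equation*}
This estimate and \eqref{U1}-\eqref{U4} imply \eqref{v}.
\qed

\noindent{\bf Proof of Theorem~\ref{thm:step}.} Let $t_1$ and $v$ be as in Lemmata~\ref{lem:split} and \ref{lem:approx}. For $t\in[t_1,T]$ we set $w(t):=u(t)-v\in V$, with $v$ independent of time, and we test \eqref{ns} with $w$. Observe that
\begin{equation*}
2(\nabla u,\nabla w)=Z+\|\nabla w\|^2-\|\nabla v\|^2,
\end{equation*}
\begin{equation*}
\big((u\cdot\nabla)u,w\big)=\big((w\cdot\nabla)v,w\big)+\big((v\cdot\nabla)v,w\big).
\end{equation*}
Therefore
\begin{equation*}
\frac{\rmd}{\rmd t}\|w\|^2+Z\le\|\nabla v\|^2+2\|\nabla v\|_\infty\|w\|^2+2\big(\|v\|_\infty\|\nabla v\|+R\big)\|w\| .
\end{equation*}
Since $\Gamma/L^2=1/\tau$, the bounds \eqref{v} give
\begin{equation*}
\|\nabla v\|_\infty\le\frac C\tau,\qquad\|\nabla v\|^2+\|v\|_\infty\|\nabla v\|\le\frac{C\,\Gamma}\tau .
\end{equation*}
We also have $\Gamma\ge1$ and $R\le\Gamma/\tau$. Thus
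\begin{equation*}
\frac{\rmd}{\rmd t}\|w\|^2+Z\le\frac C\tau\big(\|w\|^2+\Gamma^2\big).
\end{equation*}
As $\tau\le T-t_1\le2\tau$, Gronwall's lemma and the first bound in \eqref{v} yield
\begin{equation*}
D_T(\tau)\le\int_{t_1}^TZ(t)\,\rmd t\le C\big(\|w(t_1)\|^2+\Gamma^2\big)\le C\,\Gamma^2\log\Lambda .
\end{equation*}
This is \eqref{step}, because $\Gamma=Q/\Lambda$.
\qed

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:1}}
\label{sec:4}

Lemma~\ref{lem:lady} gives a good bound at time $T$ as soon as $D_T(\tau)$ is much smaller than $R$. We use Theorem~\ref{thm:step} to show that this happens for some $\tau$ which is not too small.

\begin{lemma}
\label{lem:iter}
There is $R_1$, depending only on the shape of $\Omega$, such that for all $R\ge R_1$ and $T>0$ one can find $\tau<\min\{T,1\}$ with
\begin{equation*}
D_T(\tau)\le R^{1/2},\qquad\tau\ge\min\{T,1\}\,\rme^{-C\Theta(R)} .
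\end{equation*}
\end{lemma}
\proof Let $\kappa:=\Lambda/\sqrt{C_*\log\Lambda}$. We choose $R_1\ge R_0$ so that $1\le\kappa\le R^{1/4}$ for $R\ge R_1$. For $n\ge0$ we set
\begin{equation*}
\tau_n:=(2\Lambda^2)^{-n}R^{-4}\min\{T,1\},\qquad D_n:=D_T(\tau_n).
\end{equation*}
The sequence $D_n$ is nonincreasing, and $D_0\le2R^2$ by \eqref{energy}. For $n\ge1$, the hypotheses of Theorem~\ref{thm:step} hold with $\tau=\tau_n$ and $Q=\max\{D_{n-1}-D_n,\,R^{1/4}\}$. Hence
\begin{equation*}
\kappa\sqrt{D_n}\le\max\{D_{n-1}-D_n,\,R^{1/4}\}.
\end{equation*}

Suppose that $D_n>R^{1/2}$. Then the left side exceeds $R^{1/4}$, so the maximum is $D_{n-1}-D_n$. Since also $\kappa\le\sqrt{D_n}$, we get
\begin{equation*}
D_{n-1}\ge D_n+\kappa\sqrt{D_n}\ge\Big(\sqrt{D_n}+\frac\kappa3\Big)^2 .
\end{equation*}
The same reasoning applies to each of the indices $1,\dots,n$. Adding up, we find $n\kappa/3\le\sqrt{D_0}\le\sqrt2\,R$.

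Consequently $D_N\le R^{1/2}$ for $N:=\lceil5R/\kappa\rceil$. We take $\tau=\tau_N$, and observe that
\begin{equation*}
\log\frac{\min\{T,1\}}{\tau_N}=4\Lambda+N\log(2\Lambda^2)\le\frac{CR\,(\log\Lambda)^{3/2}}\Lambda=C\Theta(R).
\end{equation*}
The lemma is proved.
\qed

\noindent{\bf Proof of Theorem~\ref{thm:main}.} It is enough to treat $R\ge R_1$. Indeed, if $16\le R<R_1$ then \eqref{R} holds with $R_1$ in place of $R$, while $\Theta(R)\ge1$, so this case only changes the constant $C$.

Given $T>0$, we insert in \eqref{lady} the value of $\tau$ provided by Lemma~\ref{lem:iter}. This gives
\begin{equation*}
Z(T)+\|\partial_tu(T)\|\le\frac{CR^2}{\min\{T,1\}}\,\exp\big[C\Theta(R)+CR^{1/2}\big]\le\Big(1+\frac1T\Big)\,\rme^{C\Theta(R)} .
\end{equation*}
In the original units this is \eqref{main}.
\qed

\noindent{\bf Proof of Corollary~\ref{cor:1}.} We return to the units \eqref{units}. The attractor is invariant, and it is contained in the ball $\|u\|\le G$ by the energy inequality. Each of its points is thus the value at $t=1$ of a solution for which \eqref{R} holds with $R=G$. The first bound in i) then follows from \eqref{main}.

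Let now $\partial\Omega$ be of class $C^2$, and let $A$ be the Stokes operator. We recall that $\|u\|_{H^2}\le C\|Au\|$, that $\|u\|_\infty^2\le C\|u\|\,\|Au\|$, and that $\mc A$ is contained in the domain of $A$, see \cite{CF,T}. By \eqref{energy},
\begin{equation}
\label{agmon}
\|(u\cdot\nabla)u\|^2\le CR\,\|Au\|\,Z .
\end{equation}
On $\mc A$, equation \eqref{ns} gives $\|Au\|\le G+\|\partial_tu\|+\|(u\cdot\nabla)u\|$. By \eqref{agmon} this implies $\|Au\|\le2G+2\|\partial_tu\|+CGZ$. The remaining bounds in i) are now a consequence of \eqref{main}.

To prove ii), we test \eqref{ns} with $Au$ and use \eqref{agmon}. This gives
\begin{equation*}
\frac{\rmd Z}{\rmd t}+\|Au\|^2\le2R^2+CR\,\|Au\|\,Z,\qquad\text{whence}\qquad\frac{\rmd Z}{\rmd t}\le CR^2(1+Z)^2 .
\end{equation*}
Therefore $1+Z(t)\le2(1+Z(0))$ up to the time $t_*:=[2CR^2(1+Z(0))]^{-1}$. For $t\ge t_*$, Theorem~\ref{thm:main} yields
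\begin{equation*}
Z(t)\le\big(1+t_*^{-1}\big)\,\rme^{C\Theta(R)}\le CR^2(1+Z(0))\,\rme^{C\Theta(R)},
\end{equation*}
and the factor $CR^2$ can be absorbed into the exponential.
\qed

\begin{remark}\rm
The power of $R$ in $\Theta(R)$ comes from the square in \eqref{step}. If $D_T(\tau)$ could be bounded linearly by the dissipation in $[T-C\tau,T-\tau]$, the iteration in Lemma~\ref{lem:iter} would stop after $O(\log R)$ steps and would give a polynomial bound. We do not know whether such an inequality is true.
\end{remark}

\end{document}
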